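\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{nthm}{Theorem}
\newtheorem*{nprop}{Proposition}
\newtheorem*{nlem}{Lemma}
\newtheorem*{ncor}{Corollary}
\newcommand{\spoint}{\par\medskip\noindent\refstepcounter{subsection}{\bf\thesubsection.} }
\newcommand{\tpoint}[1]{\spoint{\em #1.} }
\newcommand{\mf}{\mathfrak}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On Resonances for Bruhat--Tits Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We continue the resolvent of a symmetric isotropic random walk on the building of a split $p$-adic group through the top of its spectrum, and find all singularities on the real axis of the resulting sheet. In every rank they are indexed by the non-zero nilpotent orbits of the dual Lie algebra. The distinguished orbits contribute simple poles, whose residues we compute, and the other orbits contribute branch points.
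\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\spoint Let $\bG$ be a split simple group over a non-archimedean local field, and let $A$ be a symmetric isotropic random walk of finite range on the hyperspecial vertices of its building. The kernel of $(z-A)^{-1}$ is holomorphic off the spectrum of $A$. It can be continued through the spectrum near the upper edge $z_0$, and the poles of the continuation are the \emph{resonances} of $A$. On the $(q+1)$-regular tree, Kesten's formula \cite{kes} exhibits a resonance at $q+1$. In this note we determine, in every rank, the singularities of the continuation along $(z_0,\infty)$.

The answer (Theorem \ref{main}) involves the Langlands dual Lie algebra $\mf g$. Let $\chi$ be the Satake transform of $A$. Each non-zero nilpotent orbit of $\mf g$, with neutral element $h$, produces a singularity at $\chi(q^{h/2})$, and there are no others. The singularity has exponent $c/2-1$, where $c$ is the dimension of the reductive centralizer. It is a pole exactly when the orbit is distinguished, and its residue is then an explicit multiple of a spherical function. Thus the resonances are indexed by one orbit in type $A_r$, and by $2,4,3,6,11$ orbits in types $G_2,F_4,E_6,E_7,E_8$. We also deduce that in rank at least two the generating function of the return probabilities is never algebraic.

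\spoint The difficulty in higher rank is one of cancellation. The continuation is an integral of the Plancherel density over a level set of $\chi$, and this density has poles along a hyperplane arrangement. Every intersection of the hyperplanes can pinch the contour. Many of these pinches cancel against zeros of the density, and the intersections that survive are in general far from being normal crossings.

\spoint We avoid the arrangement altogether. The numerator of the density is the Jacobian in Weyl's integration formula, and the reciprocal of the denominator is an integral over the unit sphere of $\mf g$. After both substitutions the poles lie on a single smooth hypersurface. The critical points of $\chi$ on this hypersurface solve
\[
[X,e]=e,\qquad [e,e^*]=\nabla\chi(X).
\]
We show in \S\ref{s:crit} that they form one non-degenerate critical manifold for each non-zero nilpotent orbit. The theorem then follows from Morse theory and stationary phase.

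\tpoint{Relation to previous work} The corresponding problem for Riemannian symmetric spaces has been studied for some time. The resolvent was continued past the edge of the spectrum by Mazzeo and Vasy \cite{mv} and by Strohmaier \cite{str}. Resonances and their residues were found in rank one by Miatello and Will \cite{mw} and by Hilgert and Pasquale \cite{hp}, and for several spaces of rank two by Hilgert, Pasquale and Przebinda \cite{hpp1,hpp2}. For buildings, local limit theorems and the behaviour of the Green function up to $z_0$ are known; see \cite{cm,par,tro}. We know of no earlier determination of resonances for an irreducible building of rank greater than one.

That nilpotent orbits organize the residues of Macdonald's density is familiar from a different problem, the spectral decomposition of Hecke algebras and of Borel Eisenstein series. We refer to Heckman and Opdam \cite{ho}, Kazhdan and Okounkov \cite{ko}, and De Martino, Heiermann and Opdam \cite{dho}. Trading such residues for an integral governed by a moment map is the idea of non-abelian localization \cite{wit,jk}; see also \cite{mns}. The convexity argument in \S\ref{exist} is that of Kempf and Ness \cite{kn}, and the appendix is a form of Leray's analysis of a simple pinch \cite{ler}.

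\tpoint{On our assumptions} We treat the sheet adjacent to the upper edge of the spectrum, along its real axis. This corresponds to the half-line on which the resonances of \cite{mw,hp} lie. We do not classify the singularities away from this axis or on other sheets. We also take $\bG$ to be split. Most non-split groups have unequal parameters, and then the integral formula of \S\ref{matrix} does not apply as it stands.

\section{Basic Notations on the Dual Group}

\spoint Fix a prime power $q$. Let $G$ be a simple, simply connected complex group of rank $r$ and dimension $N$. We write $\mf g$ for its Lie algebra, $T$ for a maximal torus, $\Phi$ for the roots, $W$ for the Weyl group, and $\Lambda$ for the character lattice. Put $\mf a=X_*(T)\otimes\mathbb R$, and $q^\lambda=\exp(\lambda\log q)\in T$ for $\lambda\in\mf a_{\mathbb C}$.

Choose a compact form $U\subset G$ containing $T_c=\exp(i\mf a)$, with Lie algebra $\mf u$, and put $\mf p=i\mf u$. Let $e\mapsto e^*$ be the antilinear map of $\mf g$ that is the identity on $\mf p$. Let $(\cdot,\cdot)$ be the positive multiple of the Killing form for which $X_*(T)$ has covolume $(\log q)^r$ in $\mf a$, and put $|e|^2=(e,e^*)$. All volumes refer to this norm. In particular $\vol(T_c)=(2\pi\log q)^r$. The \emph{moment map} is
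\begin{equation}\label{mu}
\mu(e)=[e,e^*]\in\mf p,\qquad (X,\mu(e))=([X,e],e^*)\quad(X\in\mf p).
\end{equation}

\spoint Given $\lambda\in\mf a$, let $\mf g_j$ be the $j$-eigenspace of $\ad\lambda$, and let $\Phi_j$ be the set of roots with $\alpha(\lambda)=j$. We denote by $G_0,U_0,W_0,\mf u_0,\mf p_0$ the centralizers of $\lambda$. Note that $\mu(\mf g_1)\subset\mf p_0$. Since
\begin{equation}\label{proper}
(\lambda,\mu(e))=|e|^2\qquad(e\in\mf g_1),
\end{equation}
the restriction of $\mu$ to $\mf g_1$ is proper.

\spoint\label{nilp} Let $\cO\subset\mf g$ be a non-zero nilpotent orbit, and let $(e,h,e')$ be an $\mf{sl}_2$-triple with $e\in\cO$. We write $\lambda_\cO\in\mf a$ for the dominant conjugate of $h/2$, $C_\cO$ for the centralizer of the triple in $G$, and $c(\cO)=\dim C_\cO$. The orbit is \emph{distinguished} if $c(\cO)=0$. We use the following standard facts; see \cite{cmcg}, and also \cite{sek} for (iii) and \cite{vin} for (iv).
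\begin{enumerate}
\item[(i)] There are finitely many orbits, and $\cO$ is determined by $\lambda_\cO$.
\item[(ii)] Let $\lambda=\lambda_\cO$. The elements $e\in\mf g_1$ having $2\lambda$ as a neutral element form one $G_0$-orbit. For such $e$ we have $[\mf g_0,e]=\mf g_1$, and the stabilizer of $e$ in $G_0$ is the centralizer of the triple. Thus $c(\cO)=\dim\mf g_0-\dim\mf g_1$. Moreover $\dim\mf g_{1/2}$ is even.
\item[(iii)] Some $e$ as in (ii) satisfies $\mu(e)=\lambda$.
\item[(iv)] If $X$ is semisimple and $[X,e]=e\ne0$, then $e$ lies in a triple $(e,h,e')$ with $[X,h]=0$ and $[X,e']=-e'$.
\end{enumerate}

\section{Recollections on Spherical Functions}

\spoint Let $\mathcal K$ be a non-archimedean local field whose residue field has $q$ elements. Let $\bG$ be the group of $\mathcal K$-points of the split adjoint group dual to $G$, and let $K\subset\bG$ be hyperspecial. Then $\cV=\bG/K$ is the set of hyperspecial vertices of the building. By the Cartan decomposition, two vertices have a relative position, which is a dominant element $\nu\in\Lambda$. Let $A_\nu$ be the adjacency operator of this relation.

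By a \emph{walk} we mean a finite sum $A=\sum a_\nu A_\nu$ with $a_\nu\ge0$ which is self-adjoint on $\ell^2(\cV)$ and whose underlying graph is connected. We do not normalize $A$ to be stochastic. The common row sum of $A$ is called its \emph{degree}.

\spoint Let $\varphi_\lambda(x,y)$, for $x,y\in\cV$, be the spherical function with Satake parameter $q^\lambda$, normalized by $\varphi_\lambda(x,x)=1$. For fixed $x,y$ it is a $W$-invariant Laurent polynomial in $q^\lambda$. We have $A\varphi_\lambda=\chi(\lambda)\varphi_\lambda$, where
\[
\chi(\lambda)=\sum_{\nu\in\Lambda}b_\nu\,q^{\nu(\lambda)}
\]
is the Satake transform of $A$. Both $\chi$ and $\lambda\mapsto\varphi_\lambda(x,y)$ are linear combinations of characters of $G$ evaluated at $q^\lambda$. So they extend to $G$-invariant entire functions on $\mf g$.

The $b_\nu$ are non-negative, and $b_\nu>0$ whenever $\nu$ is a weight of an irreducible representation whose highest weight occurs in $A$ \cite{rap}. By connectedness these weights generate $\Lambda$. By self-adjointness $b_{-\nu}=b_\nu$. Therefore
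\begin{equation}\label{convex}
\chi\text{ is even, and its Hessian is positive definite at every point of }\mf a.
\end{equation}
It also follows that the real function $q^{i\lambda}\mapsto\chi(i\lambda)$ on $T_c$ attains its maximum $z_0=\chi(0)$ only at the identity.

\spoint Put $W(q^{-1})=\sum_{w\in W}q^{-\ell(w)}$ and
\begin{equation}\label{F}
F(\lambda)=\frac{W(q^{-1})}{|W|}\,\varphi_\lambda(x,y)\prod_{\alpha\in\Phi}\frac{1-q^{\alpha(\lambda)}}{1-q^{\alpha(\lambda)-1}}.
\end{equation}
Macdonald's Plancherel formula \cite{mac} gives the kernel of $\cR(z)=(z-A)^{-1}$ as
\begin{equation}\label{planch}
\cR(z;x,y)=\frac1{(2\pi)^r}\int\frac{F(i\lambda)}{z-\chi(i\lambda)}\,d\lambda,
\end{equation}
where the integral is over $\mf a/\frac{2\pi}{\log q}X_*(T)$. The top of the spectrum of $A$ is $z_0$.

We usually suppress $x$ and $y$. A kernel is called holomorphic on an open set if all of its entries are.

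\section{The Second Sheet and Statement of the Main Result}

\spoint\label{sheet} Write $S(\cdot)$ for the unit sphere. For $\omega\in S(\mf p)$ and $z>z_0$, there is by \eqref{convex} a unique $\tau=\tau(z,\omega)>0$ with $\chi(\tau\omega)=z$, and $\partial_z\tau>0$. By compactness $\tau$ extends holomorphically in $z$ to a neighbourhood of $(z_0,\infty)$, on which $\im\tau>0$ when $\im z>0$. Define
\begin{equation}\label{D}
D(z)=\int_{S(\mf a)}F(\tau\omega)\,\tau^{r-1}\,\partial_z\tau\;d\omega .
\end{equation}
The poles of $F$ lie where $\alpha(\lambda)\in1+\frac{2\pi i}{\log q}\mathbb Z$ for some root $\alpha$. Hence $D$ is holomorphic in the upper half of a neighbourhood of $(z_0,\infty)$.

\begin{nprop}
For small $\delta>0$, the kernel $\cR$ continues from the lower half-plane across the interval $(z_0-\delta,z_0)$. The continuation $\cR^\sharp$ is holomorphic in the upper half of a neighbourhood of $(z_0-\delta,\infty)$, and
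\begin{equation}\label{jump}
\cR^\sharp(z)=\cR(z)-(2\pi i)^{1-r}D(z).
\end{equation}
\end{nprop}

\begin{proof}
Near $\tau=0$, the equation $\chi(\tau\omega)=z_0+u^2$ has a holomorphic solution $\tau_0(u,\omega)$ which is odd in $u$, even in $\omega$, and positive for $u>0$. Put
\[
V(u)=\int_{S(\mf a)}\int_0^{\tau_0(u,\omega)}F(\tau\omega)\,\tau^{r-1}\,d\tau\,d\omega .
\]
Then $V$ is holomorphic near $0$ and $V(-u)=(-1)^rV(u)$. We have $D(z)=\frac d{dz}V(\sqrt{z-z_0})$, and this extends $D$ to $0\le\arg(z-z_0)\le\pi$ near $z_0$.

For $s<z_0$ close to $z_0$, the spectral measure in \eqref{planch} gives the interval $[s,z_0]$ the mass $(2\pi i)^{-r}V(i\sqrt{z_0-s})$. So its density is $-(2\pi i)^{-r}D(s)$. Finally, $\cR(s-i0)-\cR(s+i0)$ is $2\pi i$ times this density.
\end{proof}

\spoint\label{main} For a non-zero nilpotent orbit $\cO$, put $z_\cO=\chi(\lambda_\cO)$ and $\varphi_\cO=\varphi_{\lambda_\cO}$. If $\cO$ is distinguished, put also
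\begin{equation}\label{gamma}
\gamma_\cO=\frac{W(q^{-1})}{|C_\cO|}\cdot
\frac{\prod_{\alpha(\lambda_\cO)\ne0}\bigl(1-q^{\alpha(\lambda_\cO)}\bigr)}
{\prod_{\alpha(\lambda_\cO)\ne1}\bigl(1-q^{\alpha(\lambda_\cO)-1}\bigr)},
\end{equation}
where both products run over $\Phi$. Our main result is the following.

\begin{nthm}
Let $A$ be any walk, let $z_1>z_0$, and write $w=z-z_1$. For small $w$ with $\im w>0$ we have
\[
\cR^\sharp(z)=H(z)+\sum_{\cO:\ z_\cO=z_1}S_\cO(z),
\]
where, with $c=c(\cO)$,
\[
S_\cO(z)=\begin{cases}
\gamma_\cO\,\varphi_\cO\,w^{-1}&\text{if }c=0,\\
H_\cO(z)\,w^{c/2-1}&\text{if $c$ is odd},\\
H_\cO(z)\,w^{c/2-1}\log w&\text{if $c$ is even and positive.}
\end{cases}
\]
The kernels $H$ and $H_\cO$ are holomorphic near $z_1$, and $H_\cO(z_1)=\kappa_\cO\varphi_\cO$. Here $\kappa_\cO$ is a non-zero constant, independent of $x$ and $y$, whose argument dep�ends only on $r$ and $c$. The constant $\gamma_\cO$ has sign $(-1)^r$.
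\end{nthm}

\spoint The assertions about signs and arguments rule out cancellation between orbits that happen to have the same value $z_\cO$.

\begin{ncor}
\begin{enumerate}
\item The singular points of $\cR^\sharp$ in $(z_0,\infty)$ are exactly the $z_\cO$, and a term $w^{-1}$ occurs exactly at those with $\cO$ distinguished. The same holds for the single function $\cR^\sharp(z;x,x)$.
\item If $r\ge2$, the series $\sum_kA^k(x,x)u^k$ is not algebraic.
\end{enumerate}
\end{ncor}

\begin{proof}
Part (1) follows from $\varphi_\cO(x,x)=1$. For (2), note that the series equals $u^{-1}\cR(u^{-1};x,x)$, so it suffices to find infinitely many branches.

If $r\ge3$, take the orbit of a regular nilpotent element in a Levi subalgebra of corank two. Then $C_\cO$ has rank two, so $c(\cO)$ is even and positive. Among the orbits with the same $z_\cO$ and even positive $c$, those with least $c$ give logarithmic terms whose leading coefficients cannot cancel.

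If $r=2$, then $D$ is single valued near $z_0$, and it is non-zero by (1). By \eqref{jump}, each turn around $z_0$ adds the same non-zero multiple of $D$ to $\cR$.
\end{proof}

\tpoint{Remarks} The operator with kernel $\varphi_\cO$ maps the finitely supported functions on $\cV$ onto the span of the translates of the spherical function. So the residue belonging to a distinguished orbit has as its image the irreducible spherical representation with Satake parameter $q^{\lambda_\cO}$. The quotient of products in \eqref{gamma} is the one that occurs in formal degrees of Iwahori-spherical discrete series \cite{ree}.

If $\cO$ lies in the boundary of $\cO'$, then $z_0<z_\cO<z_{\cO'}$. Indeed, for dominant $\nu$, the integer $2\nu(\lambda_\cO)$ is the largest $k$ such that $e^k\neq0$ in the representation of highest weight $\nu$, where $e\in\cO$. Hence $\lambda_\cO$ lies in the convex hull of $W\lambda_{\cO'}$, and \eqref{convex} applies. In particular the regular orbit gives the last singularity, and it is always a simple pole. It corresponds to the trivial representation and lies at the degree of $A$.

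\tpoint{The rank one case, and two others} For the adjacency operator of the tree,
\[
\cR^\sharp(z;x,x)=\frac{2q}{(q-1)z-(q+1)\sqrt{z^2-4q}} .
\]
The residue at $q+1$ is $(1-q)/2$. This agrees with \eqref{gamma}, since $C_\cO=\{\pm1\}$.

For the adjacency operator of the building of $\mathrm{PGL}_3$ we have $z_0=6q$. The minimal orbit gives an inverse square root singularity at $2q(1+q^{1/2}+q^{-1/2})$. The regular orbit gives a pole at $2(q^2+q+1)$, with $\gamma_\cO=(q-1)(q^2-1)/3$.

In type $G_2$ the orbits are totally ordered. For every walk, one meets two square root branch points and then two simple poles. The first pole comes from the subregular orbit, for which $C_\cO=S_3$ and $\gamma_\cO=q(q-1)^2(q^2-q+1)/6$.

\section{Critical Points and Nilpotent Orbits}\label{s:crit}

In this section $\chi$ may be any $G$-invariant entire function which is real on $\mf a$ and satisfies \eqref{convex}. We study the $U$-invariant function
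\[
\Psi(X,e)=(X,\mu(e))-|e|^2-\chi(X)\qquad\text{on }\mf p\times(\mf g\setminus0).
\]
By \eqref{mu}, its critical points are the solutions of
\begin{equation}\label{crit}
[X,e]=e,\qquad \mu(e)=\nabla\chi(X).
\end{equation}
Up to conjugation by $U$ we may take $X=\lambda\in\mf a$ dominant. Then $\xi=\nabla\chi(\lambda)$ is fixed by $U_0$. So it lies in $\mf a$ and is central in $\mf g_0$.

\spoint\label{neutral} We first locate the critical points.

\begin{nlem}
If $(\lambda,e)$ solves \eqref{crit}, then $e$ is nilpotent and $2\lambda$ is a neutral element for $e$.
\end{nlem}

\begin{proof}
Choose a triple $(e,h,e')$ as in \S\ref{nilp}(iv). The element $Y=\lambda-h/2$ commutes with the triple, so $(\xi,Y)=([Y,e],e^*)=0$.

Since $h\in\mf g_0$ is semisimple with real eigenvalues, some $g\in G_0$ conjugates it into $\mf a$. Replace the triple and $Y$ by their conjugates under $g$. As $g$ fixes $\lambda$ and $\xi$, we now have $h,Y\in\mf a$, $\lambda=h/2+Y$ and $(\xi,Y)=0$.

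The Weyl element of the triple conjugates $h/2+sY$ to $-h/2+sY$, and $\chi$ is even. Hence $s\mapsto\chi(h/2+sY)$ is even, and its derivative vanishes at $s=0$. Its derivative at $s=1$ is $(\xi,Y)=0$. By strict convexity, $Y=0$.
\end{proof}

\spoint\label{nondeg} Next we compute the Hessian. Let $(\lambda,e)$ solve \eqref{crit}, and let $\cO$ be the orbit of $e$. Put $d=\dim\mf g_0$, $n=\dim\mf g_1$ and $c=c(\cO)=d-n$.

\begin{nlem}
\begin{enumerate}
\item The kernel of $d\mu_e:\mf g_1\to\mf p_0$ is $[\mf u_0,e]$, which has real dimension $n$. The image is the orthogonal complement of the $c$-dimensional space $\mf p_0^e=\{Y\in\mf p_0:[Y,e]=0\}$.
\item The $U$-orbit of $(\lambda,e)$ has dimension $N-c$, and its tangent space is the kernel of the Hessian of $\Psi$.
\end{enumerate}
\end{nlem}

\begin{proof}
(1) Differentiating \eqref{mu} gives
\begin{equation}\label{dmu}
(Y,d\mu_e(v))=2\operatorname{Re}([Y,e],v^*).
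\end{equation}
So the image is orthogonal to exactly $\mf p_0^e$, and the kernel is the real orthogonal complement of $[\mf p_0,e]$. The kernel contains $[\mf u_0,e]$, because $\mu(e)=\xi$ is central in $\mf g_0$. By Lemma \ref{neutral} and \S\ref{nilp}(ii) we have $\mf g_1=[\mf u_0,e]+[\mf p_0,e]$. This sum is therefore orthogonal. Since $[\mf p_0,e]=i[\mf u_0,e]$, both summands have dimension $n$.

(2) By (1), the stabilizer of $e$ in $U_0$ has dimension $c$. A vector $(Y,v)\in\mf p\times\mf g$ lies in the kernel of the Hessian if and only if
\[
[Y,e]+[\lambda,v]-v=0,\qquad d\mu_e(v)=\chi''(\lambda)Y .
\]
Since $\mf p=\mf p_0\oplus[\mf u,\lambda]$, we may subtract a vector tangent to the orbit and assume $Y\in\mf p_0$. Then $[Y,e]$ lies in $\mf g_1$, while $[\lambda,v]-v$ has no component in $\mf g_1$. So $[Y,e]=0$ and $v\in\mf g_1$.

Pair the second equation with $Y$. By \eqref{dmu} we get $(Y,\chi''(\lambda)Y)=0$. Every element of $\mf p_0$ is $U_0$-conjugate into $\mf a$, so $\chi''(\lambda)$ is positive definite on $\mf p_0$. Hence $Y=0$, and $v\in[\mf u_0,e]$ by (1).
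\end{proof}

\spoint\label{exist} We can now classify the critical orbits.

\begin{nprop}
The map $(X,e)\mapsto G\cdot e$ is a bijection from the $U$-orbits of solutions of \eqref{crit} to the non-zero nilpotent orbits. On the solutions corresponding to $\cO$, the element $X$ is conjugate to $\lambda_\cO$.
\end{nprop}

\begin{proof}
The last statement is Lemma \ref{neutral}. Fix $\cO$, and put $\lambda=\lambda_\cO$.

\emph{Uniqueness.} Let $(\lambda,e)$ and $(\lambda,\tilde e)$ be solutions. By \S\ref{nilp}(ii) and the polar decomposition, $\tilde e=u\exp(Y)e$ with $u\in U_0$ and $Y\in\mf p_0$. Consider $s\mapsto|\exp(sY)e|^2$. By \eqref{mu} its derivative equals $2(Y,\xi)$ both at $s=0$ and at $s=1$. Its second derivative is $4|[Y,\exp(sY)e]|^2$, which must then vanish on $[0,1]$. So $[Y,e]=0$ and $\tilde e=ue$.

\emph{Existence.} For $0\le s\le1$, the function $\chi_s(X)=\frac{1-s}2(X,X)+s\chi(X)$ satisfies our hypotheses. Let $E$ be the set of $s$ for which the equations \eqref{crit} for $\chi_s$ have a solution with $X=\lambda$. By \S\ref{nilp}(iii) we have $0\in E$.

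By \eqref{proper}, such a solution has $|e|^2=(\lambda,\nabla\chi_s(\lambda))$. This is a positive continuous function of $s$, so $E$ is closed.

By Lemma \ref{nondeg}, the orbit of a solution is a compact non-degenerate critical manifold. Any small perturbation of $\Psi$ has a critical point near it: solve the critical point equations in the normal directions by the implicit function theorem, and then take a maximum along the resulting compact manifold. By Lemma \ref{neutral}, the $X$-component of the new critical point is conjugate to some $\lambda_{\cO'}$. It is also close to a conjugate of $\lambda$, so $\cO'=\cO$ by \S\ref{nilp}(i). Thus $E$ is open, and $1\in E$.
\end{proof}

Suppose that $\cO$ is distinguished, and apply the uniqueness argument with $\tilde e=e$. It shows that the stabilizer of $e$ in $G_0$ is contained in $U_0$. Hence in this case
\begin{equation}\label{fibre}
\mu^{-1}(\xi)\cap\mf g_1\cong U_0/C_\cO .
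\end{equation}

\section{Proof of Theorem \ref{main}}

Since $\cR$ is holomorphic near $(z_0,\infty)$, it suffices by \eqref{jump} to study $D$. We first find the form of its singularities, and then their coefficients.

\tpoint{A matrix integral}\label{matrix} The function
\[
\beta(s)=\frac{(1-q^s)(s-1)}{s\,(1-q^{s-1})}
\]
is analytic and positive on $\mathbb R$. For $X\in\mf p$ put
\[
a(X)=\frac{W(q^{-1})}{|W|}\,\varphi_X\,\frac{\det\beta(\ad X)}{\beta(0)^r}.
\]
This function is analytic and $U$-invariant, and on $\mf a$ we have
\begin{equation}\label{Fa}
F(\lambda)=a(\lambda)\prod_{\alpha\in\Phi}\frac{\alpha(\lambda)}{\alpha(\lambda)-1}
=\pm\frac{a(\lambda)\prod_{\alpha>0}\alpha(\lambda)^2}{\det(\ad\lambda-1)} .
\end{equation}
By Weyl's integration formula, the factor $\prod_{\alpha>0}\alpha^2$ turns \eqref{D} into an integral over $S(\mf p)$.

Next, let $L$ be a normal operator on $\mf g$ whose eigenvalues lie in an open half-plane with $0$ on its boundary. Then
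\begin{equation}\label{det}
(\det L)^{-1}=\int_{S(\mf g)}(Le,e^*)^{-N}\,de,
\end{equation}
where $de$ is the invariant probability measure. For the right half-plane this is the Gaussian integral in polar coordinates, and the general case follows by homogeneity. Formula \eqref{det} applies to $L=\tau\ad\omega-1$ when $\im\tau>0$. So, with $M=S(\mf p)\times S(\mf g)$ and a non-zero constant $C$,
\begin{equation}\label{DM}
D(z)=C\int_M\frac{a(\tau\omega)\,\tau^{N-1}\,\partial_z\tau}{f(z,\omega,e)^N}\,d\omega\,de,
\qquad f=\tau(z,\omega)\,(\omega,\mu(e))-1 .
\end{equation}

\tpoint{The form of the singularities} For real $z$ we have $\partial_zf=\partial_z\tau/\tau>0$ on $\{f=0\}$. The substitution $X=\tau\omega$ identifies $\{f=0\}$ with the hypersurface
\[
\Sigma=\{(X,e)\in\mf p\times S(\mf g):\ (X,\mu(e))=1\},
\]
and it identifies $z$ with $\chi(X)$.

At a critical point of $\chi|_\Sigma$ we have $\nabla\chi(X)=s\,\mu(e)$, with multiplier $s=(X,\nabla\chi(X))>0$. The Lagrange function is
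\[
s\bigl((X,\mu(e))-1\bigr)-\chi(X)=\Psi(X,\sqrt s\,e).
\]
So the critical points of $\chi|_\Sigma$ correspond to those of $\Psi$, and the two Hessians have the same nullity. By Lemma \ref{nondeg} and Proposition \ref{exist}, the critical set of $\chi|_\Sigma$ consists of one non-degenerate $U$-orbit for each $\cO$. Its critical value is $z_\cO$, and its codimension is
\[
(3N-2)-(N-c)=2N+c-2,\qquad c=c(\cO).
\]

We may therefore apply Proposition \ref{app} to \eqref{DM}. Near $z_1$, the function $D$ is a holomorphic function plus one term $J_\cO$ for each $\cO$ with $z_\cO=z_1$, where
\begin{equation}\label{form}
J_\cO=\begin{cases}
k_\cO\,w^{-1}+h_\cO(w)\log w&\text{if }c=0,\\
h_\cO(w)\,w^{c/2-1}&\text{if $c$ is odd},\\
h_\cO(w)\,w^{c/2-1}\log w&\text{if $c$ is even and positive.}
\end{cases}
\end{equation}
Here $k_\cO$ does not depend on $w$, and $h_\cO$ is holomorphic. Since $\varphi_X(x,y)$ is entire in $X$, the discs of holomorphy can be chosen independently of $x$ and $y$. It remains to compute the leading coefficients, and to show that $h_\cO=0$ when $c=0$.

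\tpoint{Localization} Fix $\cO$, put $\lambda=\lambda_\cO$, and use the notation of \S\ref{nondeg}. Let $\psi$ be a smooth $U$-invariant function on $\mf p$ which equals $1$ near the orbit of $\lambda$ and is supported very close to that orbit.

Insert $\psi(X)$ into the boundary value of \eqref{DM}, in which $f^{-N}$ becomes $(f+i0)^{-N}$. We obtain a compactly supported distribution $D^\psi$ on $\mathbb R$. By \S\ref{nilp}(i), the support of $\psi$ meets only the critical orbit belonging to $\cO$. So, by Proposition \ref{app}, $D^\psi$ is smooth away from $z_\cO$, and near $z_\cO$ it differs from $J_\cO(w+i0)$ by a smooth function. We shall find the behaviour of
\[
\widehat D(t)=\int D^\psi(z)\,e^{-itz}\,dz\qquad\text{as }t\to+\infty .
\]

Reversing the steps of \S\ref{matrix}, we see that $\widehat D(t)=\int_{\mf a}\psi F e^{-it\chi}$, with each denominator $\alpha-1$ in \eqref{Fa} replaced by $\alpha-1+i0$. The $|W|/|W_0|$ conjugates of $\lambda$ contribute equally. For small $Y\in\mf a$ write
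\[
(\psi F)(\lambda+Y)=b(Y)\,\frac{\prod_{\alpha\in\Phi_0}\alpha(Y)}{\prod_{\alpha\in\Phi_1}\alpha(Y)} .
\]
By \eqref{Fa}, the function $b$ extends to a smooth $U_0$-invariant function on $\mf p_0$ with small support. Moreover $b(0)/a(\lambda)$ is the product of $(-1)^{|\Phi_0|}$ and of the numbers $j/(j-1)$, one for each root in $\Phi_j$ with $j\ne0,1$. These numbers are negative only for $j=1/2$. Since $|\Phi_0|$ and $|\Phi_{1/2}|$ are even,
\begin{equation}\label{bpos}
b(0)\text{ is a positive constant times }\varphi_\cO .
\end{equation}

Now use Weyl's formula for $U_0$,
\[
\int_{\mf p_0}\phi=\frac{\vol U_0}{|W_0|\vol T_c}\int_{\mf a}\phi\prod_{\alpha\in\Phi_0,\ \alpha>0}\alpha^2,
\]
together with the Gaussian integral
\[
\det(\ad Y+i\epsilon\mid\mf g_1)^{-1}=(i\pi)^{-n}\int_{\mf g_1}e^{i(Y,\mu(v))-\epsilon|v|^2}\,dv .
\]
Since $(-1)^{|\Phi_0|/2}=i^{d-r}$, we obtain
\begin{equation}\label{Dhat}
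\widehat D(t)=i^{c-r}\,\frac{|W|\vol T_c}{\pi^n\vol U_0}\int_{\mf g_1}E_t(\mu(v))\,dv,
\end{equation}
where
\[
E_t(\eta)=\int_{\mf p_0}b(Y)\,e^{i(Y,\eta)-it\chi(\lambda+Y)}\,dY .
\]
The limit $\epsilon\to0$ is justified because $E_t$ is a Schwartz function and \eqref{proper} holds.

Let $\mathcal B$ be a small ball around $\xi$ in $\mf p_0$. If the support of $\psi$ is small enough, integration by parts gives, for every $k$,
\begin{equation}\label{decay}
E_t(\eta)=O\bigl((t+|\eta|)^{-k}\bigr)\qquad\text{for }\eta\notin t\mathcal B .
\end{equation}

\tpoint{The leading term}\label{lead} Replace $v$ by $\sqrt t\,v$ in \eqref{Dhat}; this produces a factor $t^n$. By \eqref{decay} and \eqref{proper}, we may cut off smoothly to a compact neighbourhood of $\mu^{-1}(\mathcal B)$. We are left with an oscillatory integral on $\mf p_0\times\mf g_1$ with phase
\[
(Y,\mu(v))-\chi(\lambda+Y)=\Psi(\lambda+Y,v).
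\]
Its critical points solve \eqref{crit}. So on the support of $b$ they form the $n$-dimensional manifold $\{0\}\times U_0e$.

The normal Hessian is the quadratic form
\[
2(Y,d\mu_e(v))-(Y,\chi''(\lambda)Y)\qquad\text{on }\mf p_0\times[\mf p_0,e].
\]
By Lemma \ref{nondeg}(1), the subspace $0\times[\mf p_0,e]$ is isotropic and pairs perfectly with $\mf p_0/\mf p_0^e$. The form is negative definite on $\mf p_0^e$. It is therefore non-degenerate, of rank $d+n$ and signature $-c$. By stationary phase and \eqref{bpos},
\begin{equation}\label{asym}
\widehat D(t)=i^{-r}e^{i\pi c/4}\,t^{-c/2}\,e^{-itz_\cO}\bigl(\kappa'_\cO\,\varphi_\cO+O(t^{-1})\bigr),
\qquad\kappa'_\cO>0 .
\end{equation}

\tpoint{Distinguished orbits} Suppose now that $c=0$, so that $d=n$. We show that in this case \eqref{asym} has no lower order terms.

Give $\mf g_1$ the symplectic form for which $\mu$ is the moment map of $U_0$. Up to sign it is twice the imaginary part of the Hermitian form, so its Liouville measure is $2^n\,dv$. By Lemma \ref{nondeg}(1), the fibre \eqref{fibre} is a Lagrangian $U_0$-orbit.

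By the equivariant Lagrangian neighbourhood theorem \cite{gs}, a neighbourhood of this fibre is isomorphic to a neighbourhood of the zero section in
\[
T^*(U_0/C_\cO)=U_0\times_{C_\cO}\mf p_0,
\]
with moment map $(u,\eta)\mapsto\xi+\operatorname{Ad}(u)\eta$. As $\mu$ is proper, it follows that the push-forward of $dv$ under $\mu$ equals
\[
\frac{\vol U_0}{2^n|C_\cO|}\,d\eta
\]
on $\mathcal B$, provided $\mathcal B$ is small. By homogeneity the same holds on $t\mathcal B$. From \eqref{decay} and Fourier inversion we get
\[
\int_{\mf g_1}E_t(\mu(v))\,dv=\frac{\vol U_0}{2^n|C_\cO|}\,(2\pi)^n\,b(0)\,e^{-itz_\cO}+O(t^{-\infty}).
\]

Since $|\Phi_1|-|\Phi_0|=r$, formulas \eqref{F} and \eqref{gamma} give
\[
b(0)=(-\log q)^{-r}\,\frac{|C_\cO|}{|W|}\,\gamma_\cO\,\varphi_\cO .
\]
By \eqref{bpos}, the sign of $\gamma_\cO$ is $(-1)^r$. Substituting in \eqref{Dhat}, and using $\vol T_c=(2\pi\log q)^r$, we find
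\begin{equation}\label{exact}
\widehat D(t)=(2\pi i)^r\,\gamma_\cO\,\varphi_\cO\,e^{-itz_\cO}+O(t^{-\infty}).
\end{equation}

\tpoint{Conclusion of the proof} Let $\theta_\sigma$ denote $(w+i0)^\sigma\log(w+i0)$ if $\sigma$ is a non-negative integer, and $(w+i0)^\sigma$ otherwise. After a smooth cut-off equal to $1$ near $w=0$, the Fourier transform of $\theta_\sigma$ is
\[
m_\sigma t^{-\sigma-1}+O(t^{-\infty})\qquad(t\to+\infty).
\]
Here $m_\sigma\ne0$ depends only on $\sigma$, and $m_{-1}=-2\pi i$. So the coefficients in the expansion of \eqref{form} can be read off, term by term, from the asymptotic expansion of $\widehat D$.

If $c>0$, then \eqref{asym} gives
\[
h_\cO(0)=i^{-r}e^{i\pi c/4}\,\kappa'_\cO\,\varphi_\cO/m_{c/2-1}.
\]
If $c=0$, then \eqref{exact} gives $k_\cO=-(2\pi i)^{r-1}\gamma_\cO\varphi_\cO$. It also shows that every Taylor coefficient of $h_\cO$ vanishes, so $h_\cO=0$. Multiplying by $-(2\pi i)^{1-r}$, as in \eqref{jump}, we obtain the theorem. \qed

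\appendix
\section{Integrals with a Non-degenerate Critical Orbit}

\spoint\label{app} The following statement is of a classical kind (compare \cite{ler}). We include a proof of the version used above.

Let $M$ be a compact oriented real-analytic manifold, with an analytic action of a compact group $U$ and an invariant analytic volume form. Let $f$ and $b$ be $U$-invariant analytic functions on a neighbourhood of $\{0\}\times M$ in $\mathbb R\times M$. Assume that $f$ is real and that $\partial_wf>0$ on $\Sigma=\{f=0\}$. For a positive integer $N$ and small $w$ with $\im w>0$, put
\[
J(w)=\int_M b(w,m)\,f(w,m)^{-N}\,dm .
\]

\begin{nprop}
Suppose that the critical points of $w|_\Sigma$ at level $0$ form finitely many non-degenerate $U$-orbits $Z_j$, of codimension $p_j$ in $\Sigma$. Assume that $\sigma_j=p_j/2-N\ge-1$. Then $J=h+\sum_jJ_j$, where
\[
J_j=\begin{cases}
k_jw^{-1}+h_j(w)\log w&\text{if }\sigma_j=-1,\\
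h_j(w)\,w^{\sigma_j}&\text{if }\sigma_j\notin\mathbb Z,\\
h_j(w)\,w^{\sigma_j}\log w&\text{if }\sigma_j\in\mathbb Z_{\ge0},
\end{cases}
\]
with $k_j$ constant and $h,h_j$ holomorphic near $0$.

Moreover, let $\psi$ be a smooth function which equals a constant $\psi_j$ near each $Z_j$. Then $\int_M\psi\,b\,(f+i0)^{-N}dm-\sum_j\psi_jJ_j(w+i0)$ is smooth near $w=0$.
\end{nprop}

\tpoint{Proof of Proposition \ref{app}, step 1}\label{step1} Let $M'\subset M$ be a compact domain with analytic boundary. Suppose that $0$ is a regular value of $f(0,\cdot)$ both on $M'$ and on $\partial M'$. We claim that the integral over $M'$ extends holomorphically to $w=0$.

Choose a smooth vector field $v$, tangent to $\partial M'$, whose derivative of $f(0,\cdot)$ is positive on the zero set. Push $M'$ a short distance into the complexification of $M$ in the direction $iv$, keeping its boundary inside the complexification of $\partial M'$. For small $w$ with $\im w>0$, the function $f$ does not vanish during this deformation. So the integral is unchanged, by Stokes' theorem. On the deformed chain $f$ is non-zero for all small complex $w$, which proves the claim.

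\tpoint{Proof of Proposition \ref{app}, step 2} Near level $0$, the hypersurface $\Sigma$ is the graph of an invariant analytic function $Q$ on an open subset of $M$, and $f$ is $w-Q$ times a positive analytic function. We identify $Z_j$ with its image in $M$.

By the slice theorem and the equivariant analytic Morse lemma, $Z_j$ has an invariant tubular neighbourhood whose slice is a ball $\{|y|\le\epsilon\}\subset\mathbb R^{p_j}$ on which $Q=|y_+|^2-|y_-|^2$. On the sphere $|y|=\epsilon$, the function $Q$ has no critical point at level $0$. So step 1 applies to the complement of the tubes.

Drop the index $j$. By invariance, the integral over one tube is
\[
\int_{|y|\le\epsilon}B(w,y)\,(w-Q)^{-N}\,dy,
\]
with $B$ analytic. We treat the first argument of $B$ as an independent holomorphic parameter, and set it equal to $w$ at the end. Expand $B=\sum_kB_k$ in homogeneous polynomials in $y$. If $\epsilon$ is small, then $B_k=O(4^{-k})$ on the complex ball of radius $2\epsilon$. The terms with odd $k$ integrate to zero.

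For even $k$, let $I_k(w)$ be the contribution of $B_k$, and put $s_k=\sigma+k/2$. The divergence theorem for the Euler vector field gives
\[
(s_k-w\partial_w)I_k=g_k,\qquad g_k(w)=\frac\epsilon2\int_{|y|=\epsilon}B_k\,(w-Q)^{-N}.
\]
Apply step 1 to the sphere, with the same deformation for every $k$. It shows that $g_k=\sum_lg_{kl}w^l$ is holomorphic and $O(4^{-k})$ on a fixed disc $|w|\le2\delta$. Solving the differential equation, we get
\[
I_k=c_kw^{s_k}+\sum_{l\ne s_k}\frac{g_{kl}\,w^l}{s_k-l}-g_{k,s_k}\,w^{s_k}\log w,
\]
where the last term is present only if $s_k\in\mathbb Z_{\ge0}$.

Since $I_k(i\delta)=O(4^{-k})$, we have $c_k\delta^{s_k}=O(4^{-k})$. So each of the three terms can be summed over $k$ for $|w|<\delta$. If $p$ is even, the terms $c_kw^{s_k}$ are holomorphic except when $s_k=-1$. This gives the stated form of $J_j$.

For the last assertion, subtract $\psi_j$ times the integral over the $j$-th tube, for each $j$. What remains is a sum of integrals of $(f+i0)^{-N}$ against smooth amplitudes vanishing near the $Z_j$. At the zeros of $f$ in their supports, $f(w,\cdot)$ is a submersion for small $w$, and so is its restriction to the boundaries of the tubes. Such integrals are smooth in $w$. \qed

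\begin{thebibliography}{99}

\bibitem{cm} D.~I. Cartwright and W.~M{\l}otkowski, \emph{Harmonic analysis for groups acting on triangle buildings}, J. Austral. Math. Soc. Ser. A \textbf{56} (1994).

\bibitem{cmcg} D.~H. Collingwood and W.~M. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, New York, 1993.

\bibitem{dho} M.~De Martino, V.~Heiermann, and E.~Opdam, \emph{Residue distributions, iterated residues, and the spherical automorphic spectrum}, arXiv:2207.06773.

\bibitem{gs} V.~Guillemin and S.~Sternberg, \emph{Symplectic techniques in physics}, Cambridge University Press, 1984.

\bibitem{ho} G.~J. Heckman and E.~M. Opdam, \emph{Yang's system of particles and Hecke algebras}, Ann. of Math. \textbf{145} (1997).

\bibitem{hp} J.~Hilgert and A.~Pasquale, \emph{Resonances and residue operators for symmetric spaces of rank one}, J. Math. Pures Appl. \textbf{91} (2009).

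\bibitem{hpp1} J.~Hilgert, A.~Pasquale, and T.~Przebinda, \emph{Resonances for the Laplacian on Riemannian symmetric spaces: the case of $\mathrm{SL}(3,\mathbb R)/\mathrm{SO}(3)$}, Represent. Theory \textbf{21} (2017).

\bibitem{hpp2} J.~Hilgert, A.~Pasquale, and T.~Przebinda, \emph{Resonances for the Laplacian on products of two rank one Riemannian symmetric spaces}, J. Funct. Anal. \textbf{272} (2017).

\bibitem{jk} L.~C. Jeffrey and F.~C. Kirwan, \emph{Localization for nonabelian group actions}, Topology \textbf{34} (1995).

\bibitem{ko} D.~Kazhdan and A.~Okounkov, \emph{On the unramified Eisenstein spectrum}, arXiv:2203.03486.

\bibitem{kn} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem{kes} H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959).

\bibitem{ler} J.~Leray, \emph{Le calcul diff\'erentiel et int\'egral sur une vari\'et\'e analytique complexe (Probl\`eme de Cauchy, III)}, Bull. Soc. Math. France \textbf{87} (1959).

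\bibitem{mac} I.~G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem{mv} R.~Mazzeo and A.~Vasy, \emph{Analytic continuation of the resolvent of the Laplacian on symmetric spaces of noncompact type}, J. Funct. Anal. \textbf{228} (2005).

\bibitem{mw} R.~J. Miatello and C.~E. Will, \emph{The residues of the resolvent on Damek--Ricci spaces}, Proc. Amer. Math. Soc. \textbf{128} (2000).

\bibitem{mns} G.~Moore, N.~Nekrasov, and S.~Shatashvili, \emph{Integrating over Higgs branches}, Comm. Math. Phys. \textbf{209} (2000).

\bibitem{par} J.~Parkinson, \emph{Isotropic random walks on affine buildings}, Ann. Inst. Fourier \textbf{57} (2007).

\bibitem{rap} M.~Rapoport, \emph{A positivity property of the Satake isomorphism}, Manuscripta Math. \textbf{101} (2000).

\bibitem{ree} M.~Reeder, \emph{Formal degrees and $L$-packets of unipotent discrete series representations of exceptional $p$-adic groups}, J. Reine Angew. Math. \textbf{520} (2000).

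\bibitem{sek} J.~Sekiguchi, \emph{Remarks on real nilpotent orbits of a symmetric pair}, J. Math. Soc. Japan \textbf{39} (1987).

\bibitem{str} A.~Strohmaier, \emph{Analytic continuation of resolvent kernels on noncompact symmetric spaces}, Math. Z. \textbf{250} (2005).

\bibitem{tro} B.~Trojan, \emph{Asymptotic behavior of heat kernels and Green functions on affine buildings}, arXiv:1310.2288.

\bibitem{vin} \`E.~B. Vinberg, \emph{Classification of homogeneous nilpotent elements of a semisimple graded Lie algebra}, Selecta Math. Soviet. \textbf{6} (1987).

\bibitem{wit} E.~Witten, \emph{Two dimensional gauge theories revisited}, J. Geom. Phys. \textbf{9} (1992).

\end{thebibliography}
\end{document}
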